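\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bD}{\mathbf D}
\newcommand{\bB}{\mathbf B}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The constant in von Neumann's inequality]{The best constant in von Neumann's inequality for three commuting contractions grows like the logarithm of the degree in one variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V(n)$ be the least constant such that $\|p(T_1,T_2,T_3)\|\leq V(n)\|p\|_\infty$ for all commuting contractions $T_1,T_2,T_3$ and all polynomials $p$ of degree at most $n$ in the third variable. We show that $V(n)$ is comparable to $\log n$; the upper bound is known and rests on And\^o's theorem. Equivalently, if $\|T_3\|\leq r<1$ and the degree is unrestricted, the best constant has order $\log\frac1{1-r}$ as $r\to1$. The examples are nilpotent matrices. Thus scalar polynomials in three commuting contractions already attain, up to an absolute factor, the sharp bound for polynomials in one contraction with arbitrary operator coefficients from its commutant.
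\end{abstract}
\maketitle

\section{Introduction}
Gupta, Mal, Misra and Ray \cite{GMMR} showed that $\ell_\infty^2$ is the only two-dimensional subspace of $\ell_\infty^3$ with a unique operator space structure. Their theorem, like the examples of Ray \cite{Ray}, helps to locate the limits of And\^o's theorem \cite{Ando} for linear maps. The same question for polynomials is much older. And\^o's theorem gives $\|p(T_1,T_2)\|\leq\|p\|_\infty$ for commuting contractions, the supremum being taken over the bidisc. For three commuting contractions, Parrott \cite{Parrott} showed that a unitary dilation need not exist, and Kaijser and Varopoulos \cite{Var} and Crabb and Davie \cite{CD} showed that the inequality itself fails. Whether it survives up to a constant remained open for five decades; see \cite[Chapter 1]{Pisier} and \cite[Chapter 5]{Paulsen}. The recent preprint \cite{Triples} answers this question in the negative.

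In this article we determine the order of the failure. Since two of the variables are covered by And\^o's theorem, it is enough to restrict the third. Put
\[
V(n)=\sup\|p(T_1,T_2,T_3)\|,
\]
the supremum being over all commuting contractions on Hilbert space and all polynomials with $\|p\|_\infty\leq1$ and $\deg_{z_3}p\leq n$. Let $W(r)$ be the same supremum with no condition on the degree but with $\|T_3\|\leq r<1$. We prove (Theorem~\ref{thm:main}) that, for an absolute constant $c>0$,
\[
c\log n\leq V(n)\leq 1+\frac{1+\log n}{\pi},\qquad
c\log\frac1{1-r}\leq W(r)\leq1+\frac1\pi\log\frac1{1-r^2}.
\]

The upper bounds come from a factorization argument of Daher and Pisier \cite[Chapter~4]{Pisier}, refined by Hartz \cite{Hartz}. It bounds $\sum_kA_kT_3^k$ in terms of $\sup_{|\zeta|=1}\|\sum_kA_k\zeta^k\|$ for arbitrary operators $A_k$ commuting with $T_3$. In that generality the logarithm is known to be necessary. However, Hartz observed that the operators which show this satisfy von Neumann's inequality for tuples up to a constant. He also proved that the inequality holds up to a constant for all homogeneous polynomials in three commuting contractions. What is new here is the matching lower bound: nothing is gained by knowing that the $A_k$ are polynomials in two commuting contractions. The proof does not use \cite{Triples}.

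Our route to the examples is through Hermitian forms on $\mathbb C[z_1,z_2,z_3]$ that decrease under multiplication by each variable. We couple such a form with its dual by a bilinear form, as is done for the Foguel--Hankel operators \cite[Chapter 10]{Paulsen}. The main step turns one such pair into another. It multiplies the norm of the associated functional by almost exactly $N$, and the logarithm of the degree in $z_3$ by almost exactly $N$ as well. The errors are summable, so the step can be iterated.

We conclude by explaining where the factor $N$ comes from. We place copies of the given pair at $N$ scales in $z_3$ and at many more scales in $z_1$ and $z_2$. Multiplication by a product of three Fej\'er kernels concentrates the copies on nearly disjoint parts of the torus, so that a single bounded polynomial can test them all. We then delete from each copy the monomials in a single variable. The resulting form no longer decreases, but the errors at different scales are orthogonal, and one diagonal form of mass $1+O(1/N)$ absorbs them all. Two classical devices enter: the parallel sum of positive forms \cite{AD}, and cut-off functions $e^{-h}$ with $h$ analytic, as in \cite{Jones}.

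Section~2 contains the preliminaries. Section~3 constructs the form used at a single scale, and Section~4 averages it over scales. Section~5 constructs the test polynomials. Section~6 carries out the iteration and proves the main result.

\section{Preliminaries}
Let $\mathcal P=\mathbb C[z_1,z_2,z_3]$. Integrals and the norms $\|\cdot\|_2$, $\|\cdot\|_\infty$ refer to the torus with normalized Haar measure. Products of integer vectors and inequalities between them are taken coordinatewise, and $\one=(1,1,1)$. The indices $v,w$ denote coordinates. The letters $c,C$ denote positive absolute constants, which may change from line to line.

\subsection{The upper bound}
We include the short proof of the following known estimate; see \cite[Section 2]{Hartz}.

\begin{lem}\label{lem:upper}
If $T=(T_1,T_2,T_3)$ are commuting contractions and $\deg_{z_3}p\leq n$, then
\[
\|p(T)\|\leq\Big(1+\frac1\pi\sum_{j=1}^n\frac{\|T_3\|^{2j}}{j}\Big)\|p\|_\infty .
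\]
\end{lem}
\begin{proof}
Let $a_j=4^{-j}\binom{2j}{j}$. Then $\sum_{i+j=k}a_ia_j=1$, and $a_j^2\leq1/(\pi j)$ for $j\geq1$. With $f(\zeta)=\sum_{j=0}^na_j\bar\zeta^jT_3^j$ we have
\[
p(T)=\int_{\mathbb T}f(\zeta)\,p(T_1,T_2,\zeta)\,f(\zeta).
\]
The middle factor has norm at most $\|p\|_\infty$ by And\^o's theorem. For a unit vector $x$, both $\int\|f(\zeta)x\|^2$ and $\int\|f(\zeta)^*x\|^2$ are at most $\sum_{j\leq n} a_j^2\|T_3\|^{2j}$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Admissible pairs}
By a \emph{form} we mean a Hermitian form $E(u,u')$ on $\mathcal P$, and we write $E(u)=E(u,u)$. For a form $E$ and a bilinear map $\Pi:\mathcal P\times\mathcal P\to\mathbb C$, put
\[
\partial_vE(u)=E(u)-E(z_vu),\qquad \partial_v\Pi(u,u')=\Pi(z_vu,u')-\Pi(u,z_vu').
\]
We call $E$ \emph{decreasing} if $\partial_vE\geq0$ for $v=1,2,3$. We say that $E$ or $\Pi$ \emph{lives on the box} $\bn=(n_1,n_2,n_3)$ if it depends only on the coefficients of its arguments at exponents $\alpha<\bn$. A decreasing form that lives on a box is positive semidefinite, because $E(u)\geq E(z_1^{n_1}u)=0$.

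A monomial is \emph{axial} if it involves at most one variable. A polynomial is axial if all its monomials are.

\begin{defn}[Admissible pairs]\label{def:adm}
A pair $(E,\Pi)$ living on a box $\bn$ is \emph{admissible} if, for all $u,u'\in\mathcal P$ and all $v$,
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $E$ is decreasing and $|\partial_v\Pi(u,u')|^2\leq\partial_vE(u)\,\partial_vE(u')$;
\item $\Pi(1,u')=0$, and $\partial_v\Pi(u,u')=0$ whenever $u$ or $u'$ is axial;
\item $E(1)\leq1$, and each axial monomial is $E$-orthogonal to every other monomial.
\end{enumerate}
Its \emph{value} is $\sup\{|\Pi(p,1)|:p\in\mathcal P,\ \|p\|_\infty\leq1\}$. We say that it has \emph{height} $\ell$ if it lives on a box with $\log n_3\leq\ell$.
\end{defn}

\begin{lem}\label{lem:realize}
If $(E,\Pi)$ is admissible, there are commuting nilpotent contractions $T_1,T_2,T_3$ on a finite-dimensional Hilbert space such that $|\Pi(p,1)|\leq\|p(T)\|$ for all $p\in\mathcal P$. If the pair lives on $\bn$ and has value $\nu$, then $V(2n_3)\geq\nu/3$.
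\end{lem}
\begin{proof}
Put $E^*(u)=\sup\{|\Pi(u,u')|^2:E(u')\leq1\}$, so that $E^*(1)=0$. If $E^*(u)<\infty$, then by (A1),
\begin{align*}
|\Pi(z_vu,u')|&\leq E^*(u)^{1/2}E(z_vu')^{1/2}+\partial_vE(u)^{1/2}\,\partial_vE(u')^{1/2}\\
&\leq\big(E^*(u)+\partial_vE(u)\big)^{1/2}E(u')^{1/2}.
\end{align*}
Hence $E^*(z_vu)\leq E^*(u)+\partial_vE(u)$. By induction $E^*$ is finite on monomials, and so on $\mathcal P$. It is a form, being the squared norm of $\Pi(u,\cdot)$ in the dual of the Hilbert space defined by $E$. Therefore $K=E+E^*$ is a decreasing form living on $\bn$, and
\[
K(1)\leq1,\qquad|\Pi(p,1)|^2\leq E^*(p)\leq K(p).
\]
Let $T_v$ be multiplication by $z_v$ on $\mathcal P/\{K=0\}$, normed by $K^{1/2}$. These operators have the required properties.

For the last assertion, convolve $p$ in the third variable with a de la Vall\'ee Poussin kernel. This gives a polynomial of degree at most $2n_3$ in $z_3$ and of norm at most $3\|p\|_\infty$, with the same coefficients as $p$ in the box.
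\end{proof}

\begin{lem}\label{lem:seed}
There is an admissible pair of height $2$ and value $1$.
\end{lem}
\begin{proof}
Let $u_{[k]}$ be the homogeneous part of $u$ of degree $k$, and let $\Phi(u)=\hat u(3,3,3)$. Put
\[
E(u)=\sum_{k\leq4}\|u_{[k]}\|_2^2,\qquad\Pi(u,u')=\sum_{k\geq5}\Phi(u_{[k]}u').
\]
Then $\partial_vE(u)=\|u_{[4]}\|_2^2$ and $\partial_v\Pi(u,u')=\Phi(z_vu_{[4]}u'_{[4]})$, which gives (A1). Since $\Phi$ annihilates every multiple of $z_w^4$, (A2) holds, and (A3) is clear. The pair lives on $(5,5,5)$, and $\Pi(\cdot,1)=\Phi$.
\end{proof}

\subsection{Change of scale}
Let $\bD=(D_1,D_2,D_3)$ be positive integers, and write $f[\bD]=f(z_1^{D_1},z_2^{D_2},z_3^{D_3})$. Every $u\in\mathcal P$ has a unique expansion
\[
u=\sum_{0\leq l<\bD}z^l\,u_l[\bD],\qquad u_l\in\mathcal P.
\]
We call the $u_l$ the \emph{components} of $u$. Define
\[
E_\bD(u)=\sum_lE(u_l),\qquad\Pi_\bD(u,u')=\sum_l\Pi(u_l,u'_{\bD-\one-l}),\qquad\rho_\bD u=u_{\bD-\one}.
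\]
If $E$ and $\Pi$ live on $\bn$, then $E_\bD$ and $\Pi_\bD$ live on $\bD\bn$.

\begin{lem}\label{lem:scale}
For any form $E$ and any bilinear map $\Pi$, the following hold.
\begin{enumerate}
\item[(i)] There is a permutation $l\mapsto l'$ of $\{l:l_v=D_v-1\}$ such that
\[
\partial_vE_\bD(u)=\sum_{l_v=D_v-1}\partial_vE(u_l),\qquad
\partial_v\Pi_\bD(u,u')=\sum_{l_v=D_v-1}\partial_v\Pi(u_l,u'_{l'}).
\]
\item[(ii)] Let $g\in\mathcal P$ have all its exponents less than $\bD$. Then $\Pi_\bD(u,g)=\Pi(\rho_\bD(gu),1)$. If $\Pi(1,\cdot)=0$, then $\Pi_\bD(g,\cdot)=0$. If $u$ is axial, so is every component of $gu$.
\end{enumerate}
\end{lem}
\begin{proof}
If $l_v<D_v-1$, multiplication by $z_v$ raises the index $l_v$ of the component $u_l$ by one. If $l_v=D_v-1$, it resets $l_v$ to $0$ and multiplies the component by $z_v$. The terms of the first kind cancel in both differences. Those of the second kind give (i), with $l'_v=D_v-1$ and $l'_w=D_w-1-l_w$ for $w\neq v$. For (ii), the components of $g$ are constants, and $\rho_\bD(z^lu)=u_{\bD-\one-l}$ for $0\leq l<\bD$. Finally, if $u$ is axial, each monomial of $gu$ has an exponent $\gamma$ with $\gamma_w\geq D_w$ for at most one $w$.
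\end{proof}

In particular, (A1) and (A2) pass from $(E,\Pi)$ to $(E_\bD,\Pi_\bD)$.

\section{A form that vanishes on the axes}
Throughout Sections 3--5 we fix an admissible pair $(E,\Pi)$ on a box $\bn$, and write $L=\Pi(\cdot,1)$. We also fix an integer $N\geq2$ and put
\begin{gather*}
q_1=q_2=q=N^{30},\qquad q_3=N^{15},\qquad Q=q_1q_2q_3=N^{75},\\
N_1=N_2=N^{33},\qquad N_3=N,\qquad M=N_1N_2N_3=N^{67},\\
R=4N^4q,\qquad\Delta=R^3,\qquad Y=16NM\Delta^3,\qquad D=(10Y+5)\Delta .
\end{gather*}
All these numbers are at most $N^C$, and none of them depends on $(E,\Pi)$. Let $\bD=D\one$ and $\bB=(B_1,B_2,B_3)=D\bn$.

\subsection{Three frequencies}
Consider the linearly independent vectors
\[
a^1=R(-1,1,1),\qquad a^2=R^2(1,-1,1),\qquad a^3=(1,1,-1),
\]
and the set
\[
\Sigma=\{m_1a^1+m_2a^2+m_3a^3:m_v\in\mathbb Z,\ |m_v|\leq R/4\}.
\]
The coordinates of elements of $\Sigma$ are less than $\Delta$ in modulus.

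\begin{lem}\label{lem:signs}
Let $\gamma=\sum_v m_va^v$ be a non-zero element of $\Sigma$. Then no coordinate of $\gamma$ is zero. Suppose that the two coordinates other than the $w$-th are non-negative. Then $m_w>0$, and if $w=3$ then also $m_1=m_2=0$.
\end{lem}
\begin{proof}
Let $v$ be the first index in the list $2,1,3$ with $m_v\neq0$. Since $R/4<R$ and $(1+R)R/4<R^2$, the coordinates of $\gamma$ have the same signs as those of $m_va^v$. If $v\neq w$, the two coordinates of $a^v$ other than the $w$-th have opposite signs. So the hypothesis forces $v=w$ and $m_w>0$.
\end{proof}

Define
\[
g_v=q_v^{-1/2}\sum_{j=0}^{q_v-1}z^{ja^v},\qquad g=z^{\Delta\one}g_1g_2g_3,\qquad\mu=|g|^2.
\]
Then $g$ is a polynomial with exponents less than $2\Delta\one$. The function $\mu$ is a product of three Fej\'er kernels. Its spectrum lies in $\Sigma$, and $0\leq\mu\leq Q$, $\int\mu=1$. On the torus,
\begin{equation}\label{eq:gsquare}
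g^2=z^\lambda\mu,\qquad\text{where}\quad\lambda=2\Delta\one+\sum_v(q_v-1)a^v<3\Delta\one .
\end{equation}

For $i=1,2$ and $0\leq j<q$, let $g_{i,j}=z^{\Delta\one+ja^i}\prod_{w\neq i}g_w$, so that $g=q^{-1/2}\sum_jg_{i,j}$. Put
\[
E^0(u)=E_\bD(gu),\qquad E^i(u)=\frac1q\sum_{j=0}^{q-1}E_\bD(g_{i,j}u),\qquad\Pi^0(u,u')=\Pi_\bD(gu,gu').
\]
These all live on $\bB$, and the three forms are decreasing. By Lemma~\ref{lem:scale}, the pair $(E^0,\Pi^0)$ satisfies (A1) and (A2), and
\begin{equation}\label{eq:L0}
\Pi^0(u,1)=L\big(\rho_\bD(g^2u)\big).
\end{equation}
The Cauchy--Schwarz inequality for the positive semidefinite form $\partial_vE_\bD$ gives
\begin{equation}\label{eq:dom}
\partial_vE^0\leq q\,\partial_vE^i,\qquad i=1,2,\quad v=1,2,3.
\end{equation}

\begin{lem}\label{lem:axes}
Let $k\geq0$.
\begin{enumerate}
\item[(i)] For $i=1,2$, the monomial $z_i^k$ is $E^i$-orthogonal to every other monomial, and $E^i(z_i^k)\leq1$.
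\item[(ii)] The three numbers $E^i(z^\beta,z_3^k)$, $i=0,1,2$, are equal and at most $1$ in modulus. They vanish unless $\beta=(m,m,k-m)$ with $0\leq m<q_3$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $z^\alpha$ be axial. Every monomial of $gz^\alpha$ has a single non-zero component, and this component is an axial monomial. By (A3), such a monomial is $E_\bD$-orthogonal to every other monomial, and its $E_\bD$-norm is at most $1$. Hence
\[
E^0(z^\beta,z^\alpha)=\frac1Q\sum_{j,j'}E_\bD\big(z^{\alpha+\Delta\one+\sum_vj_va^v}\big).
\]
The sum is over the pairs of triples with $0\leq j_v,j'_v<q_v$ and $\beta-\alpha=\sum_v(j_v-j'_v)a^v$. It has at most $Q$ terms, each in $[0,1]$. For $i=1,2$, the number $E^i(z^\beta,z^\alpha)$ is given by the same formula with the additional restriction $j_i=j_i'$.

If $z^\alpha=z_w^k$, the coordinates of $\beta-\alpha$ other than the $w$-th are non-negative. Both assertions now follow from Lemma~\ref{lem:signs}.
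\end{proof}

\subsection{Deleting the axes}
Let $\mathcal J$ be the ideal spanned by the monomials that are not axial. Write
\[
u=u^\circ+\hat u(0)+f_1+f_2+f_3,\qquad u^\circ\in\mathcal J,\quad f_w\in z_w\mathbb C[z_w].
\]
Let $\kappa_0=1$ and $\kappa_1=\kappa_2=\kappa=Nq$, and define
\[
G(u)=\min\Big\{\sum_{i=0}^2\kappa_iE^i(h_i):h_i\in\mathcal J,\ h_0+h_1+h_2=u^\circ\Big\}.
\]
This is the square of a quotient seminorm of a Hilbertian seminorm of finite rank. So the minimum is attained, and $G$ is a form. It lives on $\bB$ and depends only on $u^\circ$.

The form $G$ need not be decreasing. To measure the error, define weights $e_v(\alpha)$ for $0\leq\alpha<\bB$ as follows. If $\{v,w\}=\{1,2\}$, put
\begin{equation}\label{eq:e12}
e_v(\alpha)=
\begin{cases}
1+1/N&\text{if }\alpha_1=\alpha_2=0<\alpha_3,\\
\kappa&\text{if }\alpha_v=\alpha_3=0<\alpha_w,\\
Nq_3&\text{if }0<\alpha_1=\alpha_2<q_3.
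\end{cases}
\end{equation}
Put $e_3(\alpha)=\kappa$ if $\alpha_3=0$ and exactly one of $\alpha_1,\alpha_2$ is positive. In all other cases, including all $\alpha$ outside the box $\bB$, put $e_v(\alpha)=0$. Let
\[
\Gamma_v(u)=\partial_vG(u)+\sum_\alpha e_v(\alpha)|\hat u(\alpha)|^2 .
\]

\begin{prop}\label{prop:local}
For each $v$ we have $\Gamma_v\geq0$ and
\[
|\partial_v\Pi^0(u,u')|\leq(1+2/N)\,\Gamma_v(u)^{1/2}\,\Gamma_v(u')^{1/2}.
\]
\end{prop}
\begin{proof}
Everything lives on $\bB$, so we may assume that the exponents of $u$ and $u'$ lie in that box. Put $f_w'=f_w$ for $w\neq v$ and $f_v'=0$. Let $\tilde u=u^\circ+f_1'+f_2'+f_3'$, so that $(z_vu)^\circ=z_v\tilde u$. Choose $h_0,h_1,h_2$ attaining the minimum for $u$. With $\tau=(1+2/\kappa)^{-1}$, set
\[
h_0'=h_0+\tau f_3',\qquad h_i'=h_i+f_i'+\frac\tau\kappa f_3'\quad(i=1,2).
\]
Then $\sum_ih_i'=\tilde u$ and $z_vh_i'\in\mathcal J$. Therefore
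\begin{equation}\label{eq:Gz}
G(z_vu)\leq\sum_i\kappa_iE^i(h_i')-\sum_i\kappa_i\,\partial_vE^i(h_i').
\end{equation}

By Lemma~\ref{lem:axes} and the identity $\tau^2(1+2/\kappa)=\tau$, the first sum equals
\[
G(u)+\kappa E^1(f_1')+\kappa E^2(f_2')+\tau E^0(f_3')+2\tau\Re E^0(u^\circ,f_3').
\]
The same lemma gives $E^i(f_i')\leq\|f_i'\|_2^2$ for $i=1,2$, and $E^0(f_3')\leq\|f_3'\|_2^2$. The cross term is zero if $v=3$. If $v\neq3$, then
\begin{align*}
2|E^0(u^\circ,f_3')|&\leq2\sum_{0<m<q_3}\sum_{k\geq m}|\hat u(m,m,k-m)|\,|\hat u(0,0,k)|\\
&\leq\frac1N\|f_3\|_2^2+Nq_3\sum_{0<m<q_3}\sum_{k\geq0}|\hat u(m,m,k)|^2.
\end{align*}
So the first sum in \eqref{eq:Gz} is at most $G(u)+\sum_\alpha e_v(\alpha)|\hat u(\alpha)|^2$.

By \eqref{eq:dom} and the Cauchy--Schwarz inequality, the second sum in \eqref{eq:Gz} is at least
\[
\partial_vE^0(h_0')+N\partial_vE^0(h_1')+N\partial_vE^0(h_2')\geq(1+2/N)^{-1}\partial_vE^0(\tilde u).
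\]
Hence $0\leq\partial_vE^0(\tilde u)\leq(1+2/N)\Gamma_v(u)$, and likewise for $u'$. Since $u-\tilde u$ and $u'-\tilde u'$ are axial, (A2) gives $\partial_v\Pi^0(u,u')=\partial_v\Pi^0(\tilde u,\tilde u')$. Now apply (A1) for $(E^0,\Pi^0)$.
\end{proof}

\section{Averaging over scales}
Let $\mathcal S$ be the set of the $M$ integer triples $s$ with $0\leq s_v<N_v$. For $s\in\mathcal S$ put
\[
\bD_s=(B_1^{s_1},B_2^{s_2},B_3^{s_3}),\qquad G_s=G_{\bD_s},\qquad\Pi_s=(\Pi^0)_{\bD_s}.
\]
All the $G_s$ and $\Pi_s$ live on the box $\bn'=(B_1^{N_1},B_2^{N_2},B_3^{N_3})$. We shall add them with the weight $N/M=N_1^{-2}$.

In view of Lemma~\ref{lem:scale}(i), the total error in the direction $v$ at the exponent $\gamma$ is
\[
\bar e_v(\gamma)=\frac1{N_1^2}\sum_{\substack{s\in\mathcal S\\ B_v^{s_v}\mid\gamma_v+1}}e_v\big(\lfloor\gamma/\bD_s\rfloor\big),
\]
where the quotient is taken coordinatewise. It vanishes outside the box $\bn'$.

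\begin{lem}\label{lem:base}
There is a form $\Omega(u)=\sum_{\gamma<\bn'}\omega(\gamma)|\hat u(\gamma)|^2$ such that $\Omega(1)\leq1+7/N$ and
\[
\partial_v\Omega(u)\geq\sum_\gamma\bar e_v(\gamma)|\hat u(\gamma)|^2,\qquad v=1,2,3.
\]
\end{lem}
\begin{proof}
We use one observation repeatedly: for given $\gamma_w$, at most one $s_w$ satisfies
\[
0<\lfloor\gamma_w/B_w^{s_w}\rfloor<B_w .
\]
Let $\{v,w\}=\{1,2\}$, and put $\omega_v(k)=N_1^{-1}\#\{0\leq i<N_1:k<B_v^i\}$. We treat the three cases of \eqref{eq:e12} in turn.

In the first case $\gamma_v=B_v^{s_v}-1$ and $\gamma_w<B_w^{s_w}$, while $s_3$ is determined by $\gamma$. The contribution to $\bar e_v(\gamma)$ is therefore at most
\[
(1+1/N)\big(\omega_v(\gamma_v)-\omega_v(\gamma_v+1)\big)\,\omega_w(\gamma_w).
\]
In the other two cases $s_w$ is determined by $\gamma$, and $s_3$ has at most $N$ values. Together they contribute at most $\delta_v(\gamma_v)$, where
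\[
\delta_v(k)=\frac{\kappa N}{N_1^2}\#\{i<N_1:k+1=B_v^i\}+\frac{N^2q_3}{N_1^2}\#\{i<N_1,\ 0<m<q_3:k+1=(m+1)B_v^i\}.
\]
Thus $\sum_k\delta_v(k)\leq(\kappa N+N^2q_3^2)/N_1=2/N$.

For $v=3$, one of $s_1,s_2$ is determined by $\gamma$ and the other has at most $N_1$ values. Hence $\bar e_3(\gamma)\leq\delta_3(\gamma_3)$, where
\[
\delta_3(k)=\frac{2\kappa}{N_1}\#\{i<N:k+1=B_3^i\},\qquad\sum_k\delta_3(k)=\frac2N.
\]

Now put
\[
\omega(\gamma)=(1+1/N)\,\omega_1(\gamma_1)\,\omega_2(\gamma_2)+\sum_{v=1}^3\sum_{k\geq\gamma_v}\delta_v(k).
\]
Then $0\leq\omega\leq1+7/N$, and raising $\gamma_v$ by one lowers $\omega(\gamma)$ by at least $\bar e_v(\gamma)$. The last property persists when $\omega$ is replaced by $0$ outside the box $\bn'$.
\end{proof}

\begin{prop}\label{prop:global}
For any signs $\epsilon_s=\pm1$, let
\[
E'=\Omega+\frac NM\sum_{s\in\mathcal S}G_s,\qquad\Pi'=\frac NM\sum_{s\in\mathcal S}\epsilon_s\Pi_s .
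\]
Then
\[
\Big(\frac{E'}{1+7/N},\ \frac{\Pi'}{(1+7/N)(1+2/N)}\Big)
\]
is an admissible pair on the box $\bn'$.
\end{prop}
\begin{proof}
Let $u_{s,l}$ be the components of $u$ with respect to $\bD_s$. By Lemmas~\ref{lem:scale}(i) and~\ref{lem:base},
\[
\partial_vE'(u)\geq\frac NM\sum_s\sum_{l_v=B_v^{s_v}-1}\Gamma_v(u_{s,l})\geq0.
\]
Lemma~\ref{lem:scale}(i) expresses $\partial_v\Pi'$ as a sum over the same pairs $(s,l)$. Proposition~\ref{prop:local} and the Cauchy--Schwarz inequality therefore give
\[
|\partial_v\Pi'(u,u')|\leq(1+2/N)\,\partial_vE'(u)^{1/2}\,\partial_vE'(u')^{1/2}.
\]
This proves (A1). Property (A2) passes from $\Pi^0$ to each $\Pi_s$, and so to $\Pi'$. Finally, the components of an axial polynomial are axial, so $G_s(u,\cdot)=0$ when $u$ is axial. Since $\Omega$ is diagonal, (A3) follows.
\end{proof}

\section{Test polynomials}
We now show that for a suitable choice of signs the value of the new pair is almost $N$ times the value of $(E,\Pi)$. By \eqref{eq:gsquare}, \eqref{eq:L0} and Lemma~\ref{lem:scale}(ii),
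\begin{equation}\label{eq:Ls}
\Pi_s(u,1)=L\big(\rho_{D\bD_s}(z^{\lambda\bD_s}\mu_s\,u)\big),\qquad\text{where }\mu_s=\mu[\bD_s].
\end{equation}

\subsection{Cut-off functions}
Let $\varphi=1-(1-\mu/Q)^{N^4}$. This trigonometric polynomial has its spectrum in $\Sigma$ and takes values in $[0,1]$.

\begin{lem}\label{lem:phi}
We have $\int\varphi^2\leq\int\varphi\leq N^{-4}M^{-1}$ and $\int\mu\varphi\geq1-C/N$.
\end{lem}
\begin{proof}
The first assertion follows from $\varphi\leq N^4\mu/Q$ and $Q=N^8M$. For the second, the inequality $x^{1/4}e^{-x}\leq1$ gives
\[
\mu(1-\varphi)\leq\mu\,e^{-N^4\mu/Q}\leq N^{-1}Q^{1/4}\mu^{3/4}.
\]
The vectors $a^v$ are linearly independent, so the three characters $z^{a^v}$ are independent and uniformly distributed. The Fej\'er kernel of order $k$ is bounded by $\min(k,\pi^2/(k\theta^2))$ on $[-\pi,\pi]$, so the integral of its $3/4$-th power is at most $Ck^{-1/4}$. Hence $\int\mu^{3/4}\leq CQ^{-1/4}$.
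\end{proof}

For $v=1,2,3$ define
\[
\psi_v=\hat\varphi(0)+2\sum_{\gamma_v>0}\hat\varphi(\gamma)z^\gamma .
\]
By Lemma~\ref{lem:signs}, $\Re\psi_v=\varphi$. Moreover $\|\psi_v-\hat\varphi(0)\|_2^2\leq2\int\varphi^2$ and $\|\psi_v\|_\infty\leq16\Delta^3$.

Write $t\prec s$ if $t\neq s$ and $t_v>s_v$ for at most one $v$. Let $v(s,t)$ be that coordinate if it exists, and $1$ otherwise. As there are only three coordinates, any two distinct elements of $\mathcal S$ satisfy $t\prec s$ or $s\prec t$. Put
\[
\varphi_s=\varphi[\bD_s],\qquad h_s=N\sum_{t\prec s}\psi_{v(s,t)}[\bD_t],\qquad\Theta_s=\sum_{j=0}^{10Y-1}\frac{(-h_s)^j}{j!}.
\]
Then $\Re h_s=N\sum_{t\prec s}\varphi_t\geq0$ and $|h_s|\leq Y$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
|\Theta_s-e^{-h_s}|\leq\frac{Y^{10Y}}{(10Y)!}\leq e^{-Y}\leq\frac1{NM}.
\end{equation}

\begin{lem}\label{lem:sup}
On the torus, $\sum_s\varphi_s|\Theta_s|\leq1+3/N$.
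\end{lem}
\begin{proof}
Fix a point of the torus. Let $b_s=\sum_{t\prec s}\varphi_t$, and let $A(x)=\sum_{b_s\leq x}\varphi_s$ for $x\geq0$. Since any two distinct indices are related by $\prec$,
\[
A(x)^2\leq\sum_{b_s\leq x}\varphi_s^2+2\sum_{b_s\leq x}\varphi_sb_s\leq(1+2x)A(x).
\]
Consequently
\[
\sum_s\varphi_se^{-Nb_s}=\int_0^\infty A(x)Ne^{-Nx}\,dx\leq1+2/N.
\]
Now use \eqref{eq:taylor}.
\end{proof}

\begin{lem}\label{lem:diag}
For every $s$ we have $\Re\int\mu_s\varphi_s\Theta_s\geq1-C/N$.
\end{lem}
\begin{proof}
We claim that if $\gamma,\gamma',\gamma''\in\Sigma$, if $t,t'\neq s$, and if
\[
\gamma\bD_s+\gamma'\bD_t+\gamma''\bD_{t'}=0,
\]
then $\gamma=0$. Since $B_v>3\Delta$, in each coordinate the terms carrying the same power of $B_v$ must cancel among themselves. Suppose that $\gamma\neq0$ and $\gamma'\neq0$, and choose $v$ with $t_v\neq s_v$. By Lemma~\ref{lem:signs}, both $\gamma_v$ and $\gamma'_v$ are non-zero, and the third term cannot cancel both. So $\gamma\neq0$ implies $\gamma'=0$, and likewise $\gamma''=0$, which is absurd. This proves the claim.

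The claim shows that the spectra of $\mu_s$ and $|h_s|^2$ meet only at $0$. With $\gamma''=0$, it also shows that the non-constant parts of the summands of $h_s$ are mutually orthogonal. Hence, by Lemma~\ref{lem:phi},
\[
\int\mu_s|h_s|^2=\|h_s\|_2^2\leq N^2\big(N^{-8}+2N^{-4}\big)\leq3N^{-2}.
\]
As $\Re h_s\geq0$, we have $|e^{-h_s}-1|\leq|h_s|$. Therefore
\[
\Big|\int\mu_s\varphi_s\Theta_s-\int\mu\varphi\Big|\leq\Big(\int\mu_s|h_s|^2\Big)^{1/2}+\frac1{NM}\leq\frac CN,
\]
and Lemma~\ref{lem:phi} completes the proof.
\end{proof}

\subsection{The value of the new pair}
Let $p\in\mathcal P$ satisfy $\|p\|_\infty\leq1$ and $L(p)\geq0$. Define
\[
P_s=z^{D\bD_s-\one-\lambda\bD_s}\,\varphi_s\,\Theta_s\;p[D\bD_s].
\]

\begin{lem}\label{lem:test}
Each $P_s$ belongs to $\mathcal P$, and $\Pi_s(P_s,1)=L(p)\int\mu_s\varphi_s\Theta_s$.
\end{lem}
\begin{proof}
Consider the $v$-th coordinate of a frequency of a summand $\psi_{v(s,t)}[\bD_t]$ of $h_s$. If $t_v\leq s_v$, its modulus is less than $\Delta B_v^{s_v}$. If $t_v>s_v$, then $v=v(s,t)$, and the coordinate is a non-negative multiple of $B_v^{s_v+1}$. It follows that the $v$-th coordinate of any frequency of $\varphi_s\Theta_s$, or of $F=\mu_s\varphi_s\Theta_s$, has the form
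\begin{equation}\label{eq:freq}
x+yB_v^{s_v+1},\qquad|x|\leq(10Y+1)\Delta B_v^{s_v},\quad y\in\{0,1,2,\dots\}.
\end{equation}
Since $D=(10Y+5)\Delta$ and $\lambda<3\Delta\one$, all the exponents of $P_s$ are non-negative.

By \eqref{eq:Ls}, $\Pi_s(P_s,1)=L(F_0\,p)$, where $F_0[D\bD_s]$ is the part of $F$ whose frequencies are multiples of $D\bD_s$. Now $B_v^{s_v+1}=n_vDB_v^{s_v}$. So the number \eqref{eq:freq} is a multiple of $DB_v^{s_v}$ only when $x=0$, and the quotient is then $yn_v$. Thus $F_0-\int F$ lies in the ideal generated by $z_1^{n_1},z_2^{n_2},z_3^{n_3}$. The functional $L$ annihilates this ideal, because $\Pi$ lives on $\bn$.
\end{proof}

We can now record the outcome of Sections 3--5.

\begin{prop}\label{prop:step}
There is an absolute constant $C_0\geq1$ with the following property. If there is an admissible pair of height $\ell$ and value at least $\nu$, then for every integer $N\geq2C_0$ there is an admissible pair of height $N(\ell+C_0\log N)$ and value at least $(1-C_0/N)N\nu$.
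\end{prop}
\begin{proof}
Use the pair of Proposition~\ref{prop:global}. Its height is as stated, since $n_3'=(Dn_3)^N$ and $D\leq N^C$. Choose $p$ as above with $L(p)\geq(1-1/N)\nu$, and let $P=\sum_s\epsilon_sP_s$, with the same signs as in $\Pi'$. By Lemma~\ref{lem:sup}, $\|P\|_\infty\leq1+3/N$ for every choice of signs. By Lemmas~\ref{lem:diag} and~\ref{lem:test}, the average of $\Re\Pi'(P,1)$ over all choices is
\[
\frac NM\sum_s\Re\Pi_s(P_s,1)\geq(1-C/N)\,N\,L(p).
\]
Some choice of signs does at least as well as the average. The normalizing factors are all $1+O(1/N)$.
\end{proof}

\section{The counterexamples}
\begin{prop}\label{prop:iterate}
For all sufficiently large $\ell$ there is an admissible pair of height $\ell$ and value at least $c\ell$.
\end{prop}
\begin{proof}
Let $k_j=2^j\lceil2C_0\rceil$. Starting from $\ell_0=2$ and $\nu_0=1$, define
\[
\ell_{j+1}=k_j(\ell_j+C_0\log k_j),\qquad\nu_{j+1}=(1-C_0/k_j)\,k_j\nu_j .
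\]
By Lemma~\ref{lem:seed} and Proposition~\ref{prop:step}, there is an admissible pair of height $\ell_j$ and value at least $\nu_j$ for every $j$. We have $\ell_j\geq2^j$ and
\[
\frac{\nu_{j+1}}{\ell_{j+1}}=\frac{\nu_j}{\ell_j}\cdot\frac{1-C_0/k_j}{1+C_0(\log k_j)/\ell_j}.
\]
The series $\sum_j1/k_j$ and $\sum_j(\log k_j)/\ell_j$ converge, so $\nu_j\geq c\ell_j$ for all $j$.

Given $\ell\geq\ell_1$, choose $j$ with $\ell_{j+1}\leq\ell<\ell_{j+2}$. Let $N$ be the largest integer such that $N(\ell_j+C_0\log N)\leq\ell$. Then
\[
k_j\leq N\leq\ell_{j+2}/\ell_j\leq Ck_j^2,
\]
so $\log(N+1)\leq C\ell_j$. The maximality of $N$ now gives $\ell\leq CN\ell_j$. Applying Proposition~\ref{prop:step} with this $N$ to the $j$-th pair, we obtain a pair of height $\ell$ and value at least $N\nu_j/2\geq c\ell$.
\end{proof}

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that, for all $n\geq1$ and $0\leq r<1$,
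\[
c\log n\leq V(n)\leq1+\frac{1+\log n}\pi,\qquad
c\log\frac1{1-r}\leq W(r)\leq1+\frac1\pi\log\frac1{1-r^2}.
\]
The lower bounds hold already for commuting nilpotent matrices.
\end{thm}
\begin{proof}
The upper bounds follow from Lemma~\ref{lem:upper}. For large $n$, the lower bound for $V(n)$ follows from Proposition~\ref{prop:iterate} with $\ell=\log(n/2)$ and Lemma~\ref{lem:realize}. For the remaining $n$ it follows from $V(n)\geq1$, after decreasing $c$.

Since $W(r)\geq1$, we may assume that $r\geq1/2$. Let $n=\lfloor1/(1-r)\rfloor$, so that $r^{-n}\leq4$. If $\deg_{z_3}p\leq n$, then $\tilde p(z)=p(z_1,z_2,z_3/r)$ satisfies
\[
\|\tilde p\|_\infty\leq4\|p\|_\infty,\qquad\tilde p(T_1,T_2,rT_3)=p(T_1,T_2,T_3).
\]
Hence $W(r)\geq V(n)/4$.
\end{proof}

We may now compare scalar polynomials with polynomials having operator coefficients. For $0\leq m\leq n$, let $K(m,n)$ be the least constant such that
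\[
\Big\|\sum_{k=m}^nA_kT^k\Big\|\leq K(m,n)\sup_{|\zeta|=1}\Big\|\sum_{k=m}^nA_k\zeta^k\Big\|
\]
for every contraction $T$ and all operators $A_k$ commuting with $T$. Hartz \cite[Section 2]{Hartz} proved that
\[
\max\Big(1,\frac1\pi\log\frac{n+2}{m+1}\Big)\leq K(m,n)\leq2+\frac1\pi\log\frac{n+1}{m+1}.
\]
Let $V(m,n)$ be defined as $V(n)$ is, using only the polynomials in which every exponent of $z_3$ lies in $[m,n]$.

\begin{cor}
For all $0\leq m\leq n$ we have $cK(m,n)\leq V(m,n)\leq K(m,n)$.
\end{cor}
\begin{proof}
The second inequality follows from And\^o's theorem. For $m=0$ the first follows from Theorem~\ref{thm:main} and $V(0,n)\geq1$.

Let $m\geq1$ and $k=\lfloor n/m\rfloor$. Given commuting contractions $T_1,T_2,T_3$ on $\mathcal H$, define
\[
S(x_1,\dots,x_m)=(T_3x_m,x_1,\dots,x_{m-1})
\]
on $\mathcal H^m$. Then $S$ is a contraction commuting with $T_1\otimes I$ and $T_2\otimes I$, and $S^m=T_3\otimes I$. If $\|p\|_\infty\leq1$ and $\deg_{z_3}p\leq k$, the polynomial $p(z_1,z_2,z_3^m)-p(z_1,z_2,0)$ has norm at most $2$, and its exponents of $z_3$ lie in $[m,n]$. By And\^o's theorem, its value at $(T_1\otimes I,T_2\otimes I,S)$ has norm at least $\|p(T)\|-1$. Thus
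\[
V(m,n)\geq\max\big(1,(V(k)-1)/2\big)\geq c\Big(1+\log\frac{n+1}{m+1}\Big).\qedhere
\]
\end{proof}

\begin{rem}
Our polynomials have much larger degree in $z_1$ and $z_2$ than in $z_3$, since $N_1=N_2=N^{33}$. Theorem~\ref{thm:main} therefore does not determine the order of the best constant in terms of the total degree. We also do not know whether $V(n)/\log n$ converges, or whether its upper limit is $1/\pi$.
\end{rem}

\end{document}
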